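\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbf K}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\X}{\mathcal X}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\Le}{\leqslant}
\newcommand{\Ge}{\geqslant}
\DeclareMathOperator{\ad}{ad}

\title[Fusion of differential representations]{Fusion of differential
representations of simple groups and the Feigin--Loktev conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
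Differential representations of a simple algebraic group are modules over its
current algebra. A basic source of indecomposable ones is the fusion product of
irreducible representations, whose construction involves auxiliary parameters.
Feigin and Loktev conjectured in 1999 that the result does not depend on these
parameters. We disprove this conjecture for every simple group of rank at least
three, starting with $\SL_4$. The isomorphism class varies in continuous
families, and even the graded character can jump. In type $D_4$, we find four
irreducible representations whose fusion product determines the parameters up to
an affine change of variable. This example also disproves the conjecture of
Chari, Fourier, and Sagaki on truncated Weyl modules.
\end{abstract}

\maketitle

\section{Introduction}
Linear differential algebraic groups \cite{Cassidy} are the Galois groups of
linear differential equations with parameters, and algorithms for computing them
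rely on their representation theory. The irreducible differential representations
of a simple algebraic group $G$ are the usual ones, so the difficulty lies in the
indecomposable representations. Minchenko and Ovchinnikov \cite{MO} classified
those of length two for $G=\SL_2$, and a classification for all semisimple groups
is named as a goal in \cite{MOS}.

In the case of one derivation, differential representations of $G$ are modules
over the current algebra $\g[t]$, where $\g$ is the Lie algebra of $G$. A general
way of producing indecomposable $\g[t]$-modules was found by Feigin and Loktev
\cite{FL}. One places irreducible representations $V(\lambda_1),\dots,V(\lambda_n)$
at distinct points $z_1,\dots,z_n$ of the line, filters their tensor product by
the degree in $t$, and takes the associated graded module. This is the
\emph{fusion product}. Its first instance appears in \cite{MO}: for $d\Ge2$, the
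fusion product of the $\SL_2$-modules of dimensions $d$ and $2$ is dual to the
module of differential polynomials
$$
W_d=\K[x,y]_d+(x'y-xy')\cdot\K[x,y]_{d-2}.
$$
Feigin and Loktev conjectured that the fusion product does not depend on
$z_1,\dots,z_n$ and that fusion is associative. This would attach to every list
of dominant weights a canonical indecomposable differential representation, and to
every tensor product multiplicity a canonical $q$-analogue, the generalized Kostka
polynomial.

Our main result, Theorem~\ref{thm:main}, says that the conjecture is false for
every simple group of rank at least three. It fails in its narrowest form, with
irreducible factors and highest weight vectors as the cyclic vectors, and it fails
in two ways. For one list of weights, the isomorphism class of the fusion product
is not constant on any non-empty Zariski open set of parameters. For another list,
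the graded character depends on the parameters, so the generalized Kostka
polynomials are not determined by the weights. Associativity fails as well
(Corollary~\ref{cor:assoc}).

Independence of the parameters has been proved in many cases. These include all
products of irreducible representations of $\SL_2$ \cite{FF}, products giving
local Weyl modules and Demazure modules \cite{CL,FoL,CV}, products of
Kirillov--Reshetikhin modules \cite{AK,DFK,Naoi}, and the fusion powers of a
single irreducible representation \cite{KL}. We know of no earlier counterexample.
In contrast to the Kirillov--Reshetikhin case, our lists contain highest weights
that involve several fundamental weights. We do not decide the conjecture for the
groups of rank two or for products of three factors.

The proof has two parts. First, we show that adding many factors with a large
regular highest weight makes the fusion product detect a commutative problem: the
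fusion of the PBW-graded modules studied in \cite{FFL}
(Proposition~\ref{prop:reduction}). Second, we isolate in the commutative problem
the polynomials in four variables that vanish on a cycle of planes. Their leading
terms depend on the positions of the planes. Describing the dual of a fusion
product by rational functions with vanishing conditions is an idea of
\cite{SF,FF,AK}; the version that we need is proved below.

The conjecture has a companion that concerns representations of bounded order.
The largest differential representation of order less than $N$ generated by a
highest weight vector of weight $\lambda$ is the truncated Weyl module
$W_N(\lambda)$. According to a conjecture of Chari, Fourier, and Sagaki
(see \cite{CFS} and the formulations and partial results in \cite{KL,FMM}), it is
the fusion product obtained by splitting $\lambda$ into $N$ parts as evenly as
possible. In type $D_4$, we give a counterexample to both conjectures with only
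four factors (Theorem~\ref{thm:D4} and Corollary~\ref{cor:Weyl}).

Section~\ref{sec:basic} fixes the notation and defines fusion products.
Section~\ref{sec:prep} contains the reduction to the commutative problem. The main
result is proved in Section~\ref{sec:main}, which ends with the example in type
$D_4$. That example uses only Section~\ref{sec:basic} and Lemma~\ref{lem:PBW}.

\section{Basic definitions}\label{sec:basic}
Let $\K$ be a field of characteristic zero with a derivation $\partial$, possibly
zero. Let $G$ be a split simply connected almost simple group over $\mathbb Q$, and
let $\g$ be its Lie algebra over $\K$. A \emph{differential representation} of $G$
is a finite-dimensional comodule over the Hopf algebra $\K\{G\}$ of differential
polynomial functions on $G$.

The functions of order less than $N$ form a Hopf subalgebra of $\K\{G\}$. The map
$g\mapsto\sum_k(\partial^kg)\,t^k/k!$ identifies it with the coordinate ring of the
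algebraic group $G(\K[t]/t^N)$. This group is simply connected and has a perfect
Lie algebra. Therefore, as is well known, the differential representations of order
less than $N$ are the finite-dimensional modules over $\g[t]:=\g\otimes\K[t]$ on
which $\g\otimes t^N\K[t]$ acts by zero. We use the latter language from now on.

Fix simple roots $\alpha_i$, with fundamental weights $\omega_i$, and put
$\rho=\sum_i\omega_i$. For a positive root $\gamma$, let $f_\gamma$ be a root
vector of weight $-\gamma$, and let $\n$ be the span of all $f_\gamma$. We say that
$\gamma$ \emph{involves} $\alpha_i$ if $\alpha_i$ occurs in $\gamma$ with a
non-zero coefficient. Let $V(\lambda)$ be the irreducible module with highest
weight $\lambda$ and highest weight vector $v_\lambda$. By
\cite[Section~21.4]{Humphreys},
\begin{equation}\label{eq:presentation}
V(\lambda)=U(\n)\Big/\sum_iU(\n)\,f_{\alpha_i}^{\langle\lambda,\alpha_i^\vee\rangle+1}.
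\end{equation}
Moreover, $f_\gamma v_\lambda\ne0$ if and only if
$\langle\lambda,\gamma^\vee\rangle\neq0$.

In a module with highest weight $\lambda$, a vector of weight $\lambda-\nu$ is said
to have \emph{depth} $\nu$. A subscript $\nu$ will denote the part of depth $\nu$.
We write $\nu\Le\beta$ if $\beta-\nu$ is a sum of simple roots. If $\nu$ is a
combination of the simple roots from a subset $J$, then, by
\eqref{eq:presentation}, $V(\lambda)_\nu$ can be computed in the irreducible module
over the semisimple subalgebra corresponding to $J$.

Put $U=U(\n[t])$. This algebra is graded by the degree in $t$, and $U_{\Le d}$
denotes the sum of its components of degree at most $d$. Let
$\bl=(\lambda_1,\dots,\lambda_n)$ be dominant weights and let $z=(z_1,\dots,z_n)$
be pairwise distinct elements of $\K$. On
$$
T=V(\lambda_1)\otimes\dots\otimes V(\lambda_n),
$$
we let $x\otimes p\in\g[t]$ act by $\sum_ip(z_i)\,x^{(i)}$, where $x^{(i)}$ is the
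action of $x$ on the $i$th factor. Evaluation at $z$ maps $\n[t]$ onto
$\n^{\oplus n}$. Hence, $T=Uv$ for
$v=v_{\lambda_1}\otimes\dots\otimes v_{\lambda_n}$. Set
$$
F_dT:=U(\g[t])_{\Le d}\,v=U_{\Le d}\,v.
$$
The last equality follows from the Poincar\'e--Birkhoff--Witt (PBW) theorem.

\begin{definition}[\cite{FL}]
The \emph{fusion product} is the graded $\g[t]$-module
$$\F(\bl;z):=\bigoplus_{d\Ge0}F_dT/F_{d-1}T.$$
Its \emph{generator} is the image of $v$. Its \emph{graded character} is the
collection of the numbers $\dim(F_dT/F_{d-1}T)_\nu$.
\end{definition}

We call $z$ and $z'$ \emph{affinely equivalent} if $z_i'=az_i+b$ for all $i$, with
some $a,b\in\K$, $a\ne0$. The following facts are standard.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item $\F(\bl;z)$ is an indecomposable differential representation of order less
than $n$.
\item If $z$ and $z'$ are affinely equivalent, then $\F(\bl;z)\cong\F(\bl;z')$.
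\item If $\F(\bl;z)\cong\F(\bl;z')$, then the two generators have the same
annihilator.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $x\otimes t^k\prod_i(t-z_i)$ acts on $T$ by zero, so its leading term
$x\otimes t^{k+n}$ acts on $\F(\bl;z)$ by zero. The generator spans the weight
space of weight $\sum_i\lambda_i$. This gives (1) and (3). The automorphism
$t\mapsto at+b$ of $\g[t]$ preserves the filtration by degree and induces
$t\mapsto at$ on the associated graded algebra. A graded module is isomorphic to
its twist by $t\mapsto at$, which gives (2).
\end{proof}

\section{Preparation}\label{sec:prep}
\subsection{Degrees in induced modules}
Suppose that monic polynomials $P_\gamma\in\K[t]$ are given such that
$$
\fa=\bigoplus_{\gamma>0}f_\gamma\otimes P_\gamma\K[t]
$$
is a subalgebra of $\n[t]$. Order the elements $f_\gamma\otimes t^k$,
$0\Le k<\deg P_\gamma$, in any way, and let $\X$ be the set of ordered monomials in
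them, including $1$. For a cyclic $\fa$-module $B=U(\fa)v$, put
$B_{\Le d}=(U(\fa)\cap U_{\Le d})v$.

\begin{lemma}\label{lem:PBW}
The space $U(\fa)\cap U_{\Le d}$ is spanned by the products of elements
$f_\gamma\otimes t^kP_\gamma$ whose degrees add up to at most $d$. Moreover,
$$
U\otimes_{U(\fa)}B=\bigoplus_{x\in\X}x\otimes B\qquad\text{and}\qquad
U_{\Le d}(1\otimes v)=\bigoplus_{x\in\X}x\otimes B_{\Le d-\deg x}.
$$
\end{lemma}
\begin{proof}
The elements $f_\gamma\otimes t^k$, $k<\deg P_\gamma$, followed by the elements
$f_\gamma\otimes t^kP_\gamma$, $k\Ge0$, form an ordered basis of $\n[t]$. Their
leading terms are exactly the elements $f_\gamma\otimes t^k$, $k\Ge0$. By the PBW
theorem, the leading terms of the ordered monomials in this basis form a
homogeneous basis of $U$. Hence, the ordered monomials of degree at most $d$ form a
basis of $U_{\Le d}$. Each of them is an element of $\X$ times an ordered monomial
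from $U(\fa)$, and all statements follow.
\end{proof}

\subsection{Reduction to commuting root vectors}
Let $V(\lambda)^{(j)}$ be the span of the vectors obtained from $v_\lambda$ by
applying at most $j$ elements of $\n$. The associated graded space
$\overline V(\lambda)$ is a cyclic module over the symmetric algebra of $\n$, with
generator $\overline v_\lambda$. Define $T^{(j)}$ in the same way, using
$\n^{\oplus n}$. Then
$$
\overline T:=\bigoplus_jT^{(j)}/T^{(j-1)}
=\overline V(\lambda_1)\otimes\dots\otimes\overline V(\lambda_n).
$$
These objects do not depend on $z$. Let $\overline v$ be the generator of
$\overline T$. The operators $f_\gamma^{(i)}$ on $\overline T$ commute with each
other. For positive roots $\sigma=(\sigma_1,\dots,\sigma_4)$ and
$p\in\K[t_1,\dots,t_4]$, put
\begin{equation}\label{eq:bracket}
[p]_\sigma:=\sum_{1\Le i_1,\dots,i_4\Le n}p(z_{i_1},\dots,z_{i_4})\,
f_{\sigma_1}^{(i_1)}\cdots f_{\sigma_4}^{(i_4)}\,\overline v\ \in\ T^{(4)}/T^{(3)}.
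\end{equation}
Fix a sum $\beta$ of four positive roots, and set
$$
E_d(z):=\operatorname{span}\big\{[p]_\sigma\ \big|\ \deg p\Le d,\
\sigma_1+\dots+\sigma_4=\beta\big\}.
$$

Let $\ell$ be an upper bound for the coefficients of the simple roots in $\beta$.
Let $\widetilde\bl$ be the list $\bl$ followed by $m$ copies of $\ell\rho$. Let
$y=(y_1,\dots,y_m)$ be pairwise distinct elements of $\K$ different from all $z_i$.

\begin{proposition}\label{prop:reduction}
Suppose that $0\Le d<m$ and $3(n-1)\Le m+d$.
\begin{enumerate}
\item If $\F(\widetilde\bl;z,y)$ and $\F(\widetilde\bl;z',y')$ have the same graded
character, then $\dim E_d(z)=\dim E_d(z')$.
\item Let $\sigma_1+\dots+\sigma_4=\beta$, and let
$p=\sum_kp_k\,t_1^{k_1}\cdots t_4^{k_4}$ be homogeneous of degree $d+1$. The element
\begin{equation}\label{eq:element}
\sum_kp_k\,(f_{\sigma_1}\otimes t^{m+k_1})\cdots(f_{\sigma_4}\otimes t^{m+k_4})
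\end{equation}
annihilates the generator of $\F(\widetilde\bl;z,y)$ if and only if
$[p]_\sigma\in E_d(z)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\widetilde T=T\otimes V(\ell\rho)^{\otimes m}$, with generator $\widetilde v$,
and let
$$
P=(t-y_1)\cdots(t-y_m),\qquad\fa=\n\otimes P\K[t].
$$
The algebra $\fa$ acts by zero on the last $m$ factors. Since $P(z_i)\ne0$, it maps
onto $\n^{\oplus n}$ under the evaluation at $z$. Therefore,
$B:=U(\fa)\widetilde v$ is equal to $T\otimes v_{\ell\rho}^{\otimes m}$, and we
identify it with $T$.

The natural map $U\otimes_{U(\fa)}B\to\widetilde T$ is onto. By
Lemma~\ref{lem:PBW}, its source has the same dimension as
$T\otimes U(\n)^{\otimes m}$ in each depth. By \eqref{eq:presentation}, $U(\n)$ and
$V(\ell\rho)$ agree in all depths $\nu\Le\beta$. Hence, the map is bijective in
these depths, and Lemma~\ref{lem:PBW} gives
\begin{equation}\label{eq:induced}
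(F_D\widetilde T)_\nu=\bigoplus_{x\in\X}\big(x\cdot B_{\Le D-\deg x}\big)_\nu,
\qquad\nu\Le\beta,\quad D\Ge0,
\end{equation}
where each $x$ acts injectively on the relevant part of $B$. The set $\X$ depends
only on $m$, and $1$ is its only element of depth zero. By induction on $\nu$, the
graded character of $\F(\widetilde\bl;z,y)$ determines all numbers
$\dim(B_{\Le D})_\nu$, $\nu\Le\beta$. Also, by \eqref{eq:induced},
\begin{equation}\label{eq:intersect}
B_\beta\cap F_D\widetilde T=(B_{\Le D})_\beta.
\end{equation}

Now take $D=4m+d$. The space $B_{\Le D}$ is spanned by the products of elements
$f_\gamma\otimes t^kP$ of total degree at most $D$, applied to $v$. Since $D<5m$,
such a product has at most four factors. On the other hand, the elements
$f_\gamma\otimes t^kP$ with $k\Le n-1$ already span $\n^{\oplus n}$ after the
evaluation at $z$, and $3(m+n-1)\Le D$. Thus,
\begin{equation}\label{eq:sandwich}
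T^{(3)}\subset B_{\Le D}\subset T^{(4)}.
\end{equation}
Let $\varphi$ be the linear automorphism of $\overline T$ that multiplies the
component of degree $j$ of the $i$th tensor factor by $P(z_i)^j$, for all $i$ and
$j$. The class of
$$
(f_{\sigma_1}\otimes t^{k_1}P)\cdots(f_{\sigma_4}\otimes t^{k_4}P)\,v
$$
in $T^{(4)}/T^{(3)}$ is $\varphi\big([t_1^{k_1}\cdots t_4^{k_4}]_\sigma\big)$.
Therefore,
\begin{equation}\label{eq:quotient}
\big(B_{\Le D}/T^{(3)}\big)_\beta=\varphi(E_d(z)).
\end{equation}
Since $T^{(3)}$ does not depend on the parameters, this proves (1).

For (2), let $u\in U(\fa)$ be obtained from \eqref{eq:element} by replacing each
$t^{m+k_j}$ with $t^{k_j}P$. Then $u\in U_{\Le D+1}$, and its component of degree
$D+1$ is \eqref{eq:element}. So, \eqref{eq:element} annihilates the generator if
and only if $u\widetilde v\in F_D\widetilde T$. By \eqref{eq:intersect}, this means
that $uv\in B_{\Le D}$. The class of $uv$ in $T^{(4)}/T^{(3)}$ is
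$\varphi([p]_\sigma)$, and it remains to apply \eqref{eq:sandwich} and
\eqref{eq:quotient}.
\end{proof}

\section{Dependence of fusion products on the parameters}\label{sec:main}
\subsection{Four roots and four weights}\label{sec:roots}
Suppose that $G$ has rank at least three. Then its Dynkin diagram has a subdiagram
of type $A_3$, $B_3$, or $C_3$. Number the simple roots so that this subdiagram
consists of
$$
\alpha_1=\varepsilon_1-\varepsilon_2,\qquad\alpha_2=\varepsilon_2-\varepsilon_3,
\qquad\alpha_3=\varepsilon_3-\varepsilon_4,\ \ \varepsilon_3,\ \ \text{or}\ \
2\varepsilon_3,
$$
respectively, in the usual coordinates. In these three cases, put
$\eta=-\varepsilon_4$, $0$, or $\varepsilon_2$. Consider the following distinct
positive roots and dominant weights:
\begin{equation}\label{eq:data}
\begin{aligned}
\gamma_1&=\varepsilon_1+\eta,&\gamma_2&=\varepsilon_1-\varepsilon_3,&
\gamma_3&=\varepsilon_2-\varepsilon_3,&\gamma_4&=\varepsilon_2+\eta,\\
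\mu_1&=\omega_1,&\mu_2&=\omega_2+2\omega_3,&
\mu_3&=2\omega_1+\omega_2,&\mu_4&=\omega_3.
\end{aligned}
\end{equation}
From now on, an index $j\in\{1,2,3,4\}$ is read modulo $4$. The sets of simple
roots involved in $\gamma_1,\dots,\gamma_4$ are
\begin{equation}\label{eq:supports}
\{\alpha_1,\alpha_2,\alpha_3\},\quad\{\alpha_1,\alpha_2\},\quad\{\alpha_2\},\quad
\{\alpha_2,\alpha_3\}.
\end{equation}
The sum $\beta=\gamma_1+\dots+\gamma_4$ is $2\alpha_1+4\alpha_2+2\alpha_3$ in types
$A_3$ and $B_3$, and $2\alpha_1+6\alpha_2+2\alpha_3$ in type $C_3$. So, we may take
$\ell=6$ in Proposition~\ref{prop:reduction}.

\begin{lemma}\label{lem:vanish}
For every $j$, we have
$f_{\gamma_j}f_{\gamma_{j+1}}\overline v_{\mu_j}=0$ in $\overline V(\mu_j)$.
\end{lemma}
\begin{proof}
For $j=1$, we compute in the natural module of the subalgebra of rank three, with
highest weight $\varepsilon_1$. For $j=3$, we compute in the natural module of the
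subalgebra corresponding to $\alpha_2$ and $\alpha_3$, with highest weight
$\varepsilon_2$. The vectors in question have the weights
$-\varepsilon_1+\varepsilon_3-\eta$ and $-\varepsilon_2+\varepsilon_3-\eta$. Each
has at least two non-zero coordinates and so does not occur in the natural module.

For $j=2$, the depth is $\alpha_1+2\alpha_2$. The corresponding
$\mathfrak{sl}_3$-module has highest weight $\omega_2$, and its only depths are $0$,
$\alpha_2$, and $\alpha_1+\alpha_2$.

Let $j=4$. In types $A_3$ and $C_3$, the module lies in the third exterior power of
the natural module. The weight in question is $\varepsilon_3-2\eta$, which has a
coordinate $\pm2$ and so does not occur. In type $B_3$, we have the spin module,
whose weight spaces are one-dimensional. Here,
$\gamma_4+\gamma_1=\varepsilon_1+\varepsilon_2$ is a root that involves $\alpha_3$.
Hence, the part of this depth is spanned by
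$f_{\varepsilon_1+\varepsilon_2}v_{\mu_4}\in V(\mu_4)^{(1)}$, and the product of two
root vectors vanishes in $\overline V(\mu_4)$.
\end{proof}

\begin{lemma}\label{lem:functional}
Let $\sigma_1,\dots,\sigma_s$ be distinct positive roots such that $\sigma_k$
involves $\alpha_{i_k}$ for each $k$. Suppose that
$\lambda'=\lambda-\omega_{i_1}-\dots-\omega_{i_s}$ is dominant. Then there is a
linear function on $\overline V(\lambda)$ that equals $1$ on
$f_{\sigma_1}\cdots f_{\sigma_s}\overline v_\lambda$ and equals $0$ on every other
commutative monomial in the $f_\gamma$ applied to $\overline v_\lambda$.
\end{lemma}
\begin{proof}
Embed $V(\lambda)$ into
$V(\omega_{i_1})\otimes\dots\otimes V(\omega_{i_s})\otimes V(\lambda')$ by sending
$v_\lambda$ to the product of the highest weight vectors. Let $\xi_k$ be a linear
function on $V(\omega_{i_k})$ that vanishes in all depths other than $\sigma_k$ and
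satisfies $\xi_k(f_{\sigma_k}v_{\omega_{i_k}})=1$. Let $\xi'$ be the coefficient of
$v_{\lambda'}$, and put $\xi=\xi_1\otimes\dots\otimes\xi_s\otimes\xi'$.

Apply a product of at most $s$ root vectors to $v_\lambda$ and expand it by the
Leibniz rule. A term contributes to $\xi$ only if each of the first $s$ tensor
factors receives a root vector. Then each receives exactly one, and the $k$th
receives $f_{\sigma_k}$. Thus, $\xi$ vanishes on $V(\lambda)^{(s-1)}$ and induces
the required function on $V(\lambda)^{(s)}/V(\lambda)^{(s-1)}$. Extend it by zero
to the other components of $\overline V(\lambda)$.
\end{proof}

\subsection{Main result: failure of the Feigin--Loktev conjecture}

\begin{theorem}\label{thm:main}
Let $G$ have rank at least three, and let $\mu_1,\dots,\mu_4$ be given
by~\eqref{eq:data}.
\begin{enumerate}
\item Let $\widetilde\bl$ consist of $\mu_1,\mu_2,\mu_3,\mu_4$ and five copies of
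$6\rho$. If $z,z'\in\K^4$, $y,y'\in\K^5$, and
$$\F(\widetilde\bl;z,y)\cong\F(\widetilde\bl;z',y'),$$
then $z$ and $z'$ are affinely equivalent.
\item Let $\widetilde\bl$ consist of
$\mu_1,\mu_1,\mu_2,\mu_2,\mu_3,\mu_3,\mu_4,\mu_4$ and fifteen copies of $6\rho$, and
let
$$z^\circ=(1,-1,2,-2,3,-3,4,-4).$$
There is a non-empty Zariski open set $O\subset\K^8$ such that, for all $z\in O$ and
all choices of the remaining parameters $y$ and $y^\circ$, the modules
$\F(\widetilde\bl;z,y)$ and $\F(\widetilde\bl;z^\circ,y^\circ)$ have different
graded characters.
\end{enumerate}
\end{theorem}

We treat both parts together. Let $r=1$ or $2$ and $n=4r$. Let $\bl$ consist of $r$
copies of each $\mu_j$. Denote by $C_j$ the set of the $r$ parameters attached to
the copies of $\mu_j$, and put $Q_j=\prod_{c\in C_j}(t-c)$. By \eqref{eq:supports},
the set $A_j$ of those $z_i$ for which $f_{\gamma_j}v_{\lambda_i}\ne0$ is given by
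\begin{align*}
A_1&=C_1\cup C_2\cup C_3\cup C_4,&A_2&=C_1\cup C_2\cup C_3,\\
A_3&=C_2\cup C_3,&A_4&=C_2\cup C_3\cup C_4.
\end{align*}
Note that $C_j\subset A_j\cap A_{j+1}$ and $|A_1|+\dots+|A_4|=12r$.

Let $\I(z)$ be the space of all $H\in\K[t_1,\dots,t_4]$ that satisfy
$\deg_{t_j}H<|A_j|$ for all $j$ and vanish on all planes
\begin{equation}\label{eq:planes}
t_j=t_{j+1}=c,\qquad c\in C_j,\quad 1\Le j\Le4.
\end{equation}
Let $\I_{\Le e}(z)$ be its subspace of polynomials of total degree at most $e$. We
write $H_e$ for the homogeneous component of degree $e$ of $H$, and put
$$
\kappa(H):=\left(\frac{\partial H_{2r+1}}{\partial t_j}(1,1,1,1)\right)_{1\Le j\Le4}
\in\K^4.
$$
Finally, write $[p]$ for $[p]_{(\gamma_1,\dots,\gamma_4)}$. Let $E_d'(z)$ be the
space of all $[p]$ with $\deg p\Le d$. Let $E_d''(z)$ be the span of all
$[p]_\sigma$ such that $\deg p\Le d$, $\sum_j\sigma_j=\beta$, and $\sigma$ is not a
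permutation of $(\gamma_1,\dots,\gamma_4)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The argument has three ingredients:
\begin{enumerate}
\item[(a)] $E_d'(z)$ is a direct summand of $E_d(z)$ and is a space of polynomial
functions on a finite set;
\item[(b)] its annihilator is $\I_{\Le12r-5-d}(z)$;
\item[(c)] the image of $\I_{\Le2r+1}(z)$ under $\kappa$ depends on $z$.
\end{enumerate}
They are made precise in Lemmas~\ref{lem:split}, \ref{lem:duality}, and
\ref{lem:jets} below. We now deduce the theorem from these lemmas.

(1) Here $r=1$, $n=4$, and $m=5$, so Proposition~\ref{prop:reduction} applies with
$d=4$. By Lemma~\ref{lem:basic}(3) and Proposition~\ref{prop:reduction}(2), the
isomorphism class of the fusion product determines the space of forms $p$ of degree
$5$ with $[p]\in E_4(z)$. By Lemma~\ref{lem:split}, this condition is equivalent to
$[p]\in E_4'(z)$. By Lemma~\ref{lem:duality}, that space of forms determines
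$$
\{H_3\mid H\in\I_{\Le3}(z)\}
$$
and, hence, $\kappa(\I_{\Le3}(z))$. By Lemma~\ref{lem:jets}(2), the latter is the
line spanned by
$$
(z_1-z_4,\ z_2-z_1,\ z_3-z_2,\ z_4-z_3).
$$
This line determines $z$ up to affine equivalence.

(2) Here $r=2$, $n=8$, and $m=15$, so Proposition~\ref{prop:reduction} applies with
$d=14$. It is enough to find $O$ such that
$\dim E_{14}(z)>\dim E_{14}(z^\circ)$ for all $z\in O$.

The space $\I^0(z):=\I_{\Le5}(z)\cap\ker\kappa$ is the kernel of a matrix of fixed
size whose entries are polynomials in $z$. The space $E_{14}''(z)$ is the image of
another such matrix. Hence, on a Zariski open neighborhood of $z^\circ$,
$$
\dim\I^0(z)\Le\dim\I^0(z^\circ)\qquad\text{and}\qquad
\dim E_{14}''(z)\Ge\dim E_{14}''(z^\circ).
$$
Let $O$ be the set of the points of this neighborhood that have distinct
coordinates and for which $Q_1,Q_2,Q_4$ are linearly independent. It is open and
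non-empty. For $z\in O$, Lemma~\ref{lem:jets}(3) gives $\I_{\Le5}(z)=\I^0(z)$. At
$z^\circ$, we have $Q_j=t^2-j^2$, and Lemma~\ref{lem:jets}(1) gives
$\I_{\Le5}(z^\circ)\ne\I^0(z^\circ)$. Therefore,
$$
\dim\I_{\Le5}(z)<\dim\I_{\Le5}(z^\circ).
$$
By Lemma~\ref{lem:duality}, $\dim E'_{14}(z)>\dim E'_{14}(z^\circ)$. By
Lemma~\ref{lem:split}, $\dim E_{14}(z)>\dim E_{14}(z^\circ)$.
\end{proof}

Let $\Omega$ be the set of the points $a\in A_1\times\dots\times A_4$ that lie on
none of the planes~\eqref{eq:planes}. Its cardinality does not depend on $z$.

\begin{lemma}\label{lem:split}
We have $[p]=0$ if and only if $p$ vanishes on $\Omega$. Moreover, the span of all
$[p]$ has zero intersection with every $E_d''(z)$. In particular,
$E_d(z)=E_d'(z)\oplus E_d''(z)$, and $[p]\in E_d(z)$ if and only if
$[p]\in E'_d(z)$.
\end{lemma}
\begin{proof}
For $a=(z_{i_1},\dots,z_{i_4})$, put
$$
u_a=f_{\gamma_1}^{(i_1)}\cdots f_{\gamma_4}^{(i_4)}\,\overline v.
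$$
By the definition of $A_j$ and Lemma~\ref{lem:vanish}, $u_a=0$ unless $a\in\Omega$.
Thus, $[p]=\sum_{a\in\Omega}p(a)u_a$.

Let $a\in\Omega$. We claim that Lemma~\ref{lem:functional} applies, for each $i$, to
the weight $\lambda_i$ and the set of roots $\{\gamma_j\mid i_j=i\}$. We use
\eqref{eq:supports}.
\begin{itemize}
\item If $\lambda_i=\omega_1$, the set is empty or consists of one of
$\gamma_1,\gamma_2$. Both involve $\alpha_1$.
\item If $\lambda_i=\omega_3$, the set is empty or consists of one of
$\gamma_4,\gamma_1$. Both involve $\alpha_3$.
\item If $\lambda_i=\omega_2+2\omega_3$, the set contains at most one of
$\gamma_2,\gamma_3$, which we match with $\omega_2$. We match $\gamma_1$ and
$\gamma_4$, if present, with copies of $\omega_3$.
\item If $\lambda_i=2\omega_1+\omega_2$, the set contains at most one of
$\gamma_3,\gamma_4$, which we match with $\omega_2$. We match $\gamma_1$ and
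$\gamma_2$, if present, with copies of $\omega_1$.
\end{itemize}
The tensor product of the resulting linear functions equals $1$ on $u_a$. It equals
$0$ on every other monomial in the $f_\gamma^{(i)}$ applied to $\overline v$. In
particular, it vanishes on $u_b$ for $b\ne a$ and, by \eqref{eq:bracket}, on
$E_d''(z)$. So, the vectors $u_a$, $a\in\Omega$, are linearly independent modulo
$E_d''(z)$, and the lemma follows.
\end{proof}

Define a bilinear pairing on $\K[t_1,\dots,t_4]$ by letting
$\langle t_1^{k_1}\cdots t_4^{k_4},H\rangle$ be the coefficient of
$\prod_jt_j^{|A_j|-1-k_j}$ in $H$. This coefficient is zero if some exponent is
negative. The pairing does not depend on $z$.

\begin{lemma}\label{lem:duality}
Let $d,e\Ge0$ and $d+e=12r-5$. Then
$$
\dim E_d'(z)=|\Omega|-\dim\I_{\Le e}(z).
$$
A form $p$ of degree $d+1$ satisfies $[p]\in E_d'(z)$ if and only if
$\langle p,H_e\rangle=0$ for all $H\in\I_{\Le e}(z)$. The space of all such $p$
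determines $\{H_e\mid H\in\I_{\Le e}(z)\}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:split}, $E_d'(z)$ is the space of the restrictions to $\Omega$ of
the polynomials of degree at most $d$. Put $R_j=\prod_{c\in A_j}(t-c)$. To a linear
function $\psi(p)=\sum_a\psi_a\,p(a)$ on the functions on
$A_1\times\dots\times A_4$, we attach the polynomial $H$ defined by
\begin{equation}\label{eq:partial}
\frac{H}{R_1(t_1)\cdots R_4(t_4)}=\sum_a\frac{\psi_a}{(t_1-a_1)\cdots(t_4-a_4)}
=\sum_{k_1,\dots,k_4\Ge0}\frac{\psi\big(t_1^{k_1}\cdots t_4^{k_4}\big)}
{t_1^{k_1+1}\cdots t_4^{k_4+1}}.
\end{equation}
We have $H(a)=\psi_a\prod_jR_j'(a_j)$. By Lagrange interpolation, $\psi\mapsto H$
is a bijection onto the polynomials with $\deg_{t_j}H<|A_j|$. Such a polynomial
vanishes on one of the planes \eqref{eq:planes} as soon as it vanishes at the points
of $A_1\times\dots\times A_4$ in that plane, by interpolation in the two remaining
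variables. Hence, $\psi$ is supported on $\Omega$ if and only if $H\in\I(z)$.

Let $H\neq0$ have degree $e'$. The homogeneous component of highest degree of the
series \eqref{eq:partial} is $H_{e'}/\prod_jt_j^{|A_j|}$, of degree $e'-12r$. The
term indexed by $k$ has degree $-4-\sum_jk_j$. Therefore, $\psi$ vanishes on all
polynomials of degree at most $d$ if and only if $e'-12r\Le-5-d$, that is,
$e'\Le e$. This identifies the annihilator of $E_d'(z)$ with $\I_{\Le e}(z)$ and
gives the dimension formula.

For $H\in\I_{\Le e}(z)$, comparing the components of degree $e-12r$ in
\eqref{eq:partial} gives $\psi(p)=\langle p,H_e\rangle$ for every form $p$ of degree
$d+1$. This proves the second statement. The third one holds because no non-zero
form of degree $e$ with $\deg_{t_j}<|A_j|$ for all $j$ is orthogonal to all forms of
degree $d+1$.
\end{proof}

\begin{lemma}\label{lem:jets}
\begin{enumerate}
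\item Suppose that $Q_j=t^r-c_j$ for all $j$, and put $h_j=c_j-c_{j-1}$. Then there
exists $H\in\I_{\Le2r+1}(z)$ with $\kappa(H)=(h_1,h_2,h_3,h_4)\ne0$.
\item If $r=1$, then $\kappa(\I_{\Le3}(z))$ is the line spanned by
$(z_j-z_{j-1})_{1\Le j\Le4}$.
\item If $r=2$ and $Q_1,Q_2,Q_4$ are linearly independent, then
$\kappa(\I_{\Le5}(z))=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $a_j=t_j^r-c_{j-1}$ and $b_j=t_j^r-c_j$, so that $a_j-b_j=h_j$. Define
$$
H=h_1(t_1-t_4)\,b_2b_3+h_2(t_2-t_4)\,a_1b_3+h_3(t_3-t_4)\,a_1a_2.
$$
Its total degree is at most $2r+1$, and its degree in each variable is at most
$r<2r\Le|A_j|$. On the planes \eqref{eq:planes} with index $j$, we have
$$
t_j=t_{j+1},\qquad b_j=a_{j+1}=0,\qquad a_j=h_j,\qquad b_{j+1}=-h_{j+1}.
$$
For $j=1$, the third term of $H$ vanishes and the first two cancel. For $j=2$, the
first term vanishes and the last two cancel. For $j=3$ and $j=4$, all three terms
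vanish. Hence, $H\in\I(z)$. Differentiating $H_{2r+1}$ at $(1,1,1,1)$ gives
$(h_1,h_2,h_3,-h_1-h_2-h_3)$, and the last coordinate equals $h_4$. The $c_j$ are
distinct, so this vector is not zero.

For the remaining parts, let $H\in\I_{\Le2r+1}(z)$ and
$\kappa(H)=(\kappa_1,\dots,\kappa_4)$. The polynomial $H(t,t,t,t)$ has degree at
most $2r+1<4r$ and vanishes at all $4r$ parameters. So, it is zero, and the
polynomials
$$
w_j(t)=\frac{\partial H}{\partial t_j}(t,t,t,t)
$$
add up to zero. The planes \eqref{eq:planes} with index $j+1$ or $j+2$ are parallel
to the $t_j$-axis. Therefore, $w_j$ vanishes on $C_{j+1}\cup C_{j+2}$. Since
$\deg w_j\Le2r$ and the coefficient of $t^{2r}$ in $w_j$ is $\kappa_j$, we get
$w_j=\kappa_jQ_{j+1}Q_{j+2}$. Thus,
\begin{equation}\label{eq:relation}
Q_3\,(\kappa_1Q_2+\kappa_2Q_4)+Q_1\,(\kappa_3Q_4+\kappa_4Q_2)=0.
\end{equation}

(2) The polynomials $Q_3Q_2$, $Q_3Q_4$, and $Q_1Q_4$ are linearly independent,
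because the first two are independent and vanish at $z_3$, while the third does not
vanish there. So, the solutions of \eqref{eq:relation} form a space of dimension at
most one. Now apply (1) with $c_j=z_j$.

(3) Since $Q_1$ and $Q_3$ are coprime, \eqref{eq:relation} implies that
$\kappa_1Q_2+\kappa_2Q_4$ is a scalar multiple of $Q_1$. Hence,
$\kappa_1=\kappa_2=0$, and then $\kappa_3=\kappa_4=0$.
\end{proof}

Fusion is defined in \cite{FL} also for graded cyclic $\g[t]$-modules, which are
placed at the points $z_i$ by the substitution $t\mapsto t+z_i$. Any two pairs of
distinct points are affinely equivalent. Hence, as in Lemma~\ref{lem:basic}(2), the
product of two graded modules involves no parameters. The associativity conjecture
says that $\F(\bl;z)$ can be computed by iterating such products of two factors.

\begin{corollary}\label{cor:assoc}
The associativity conjecture is false for every $G$ of rank at least three.
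\end{corollary}
\begin{proof}
For a fixed bracketing, the iterated product is a single module. By
Theorem~\ref{thm:main}(1), it is isomorphic to $\F(\widetilde\bl;z,y)$ for at most
one affine equivalence class of $z\in\K^4$.
\end{proof}

\subsection{Example}\label{sec:example}
In type $D_4$, the additional factors are not needed. Let $\alpha_0$ be the central
simple root and $\alpha_1,\alpha_2,\alpha_3$ the other three. Put
\begin{equation}\label{eq:D4}
\lambda_0=\omega_0,\qquad\lambda_1=\omega_2+\omega_3,\qquad
\lambda_2=\omega_1+\omega_3,\qquad\lambda_3=\omega_1+\omega_2.
\end{equation}
The corresponding irreducible modules have dimensions $28$, $56$, $56$, and $56$.
Write $f_i=f_{\alpha_i}$. For $S\subset\{1,2,3\}$, let $S^c$ be its complement, and
let
$$
g_S=\Big(\prod_{a\in S}\ad f_a\Big)f_0.
$$
We take $g_S$ as the root vector for the root
$\gamma_S=\alpha_0+\sum_{a\in S}\alpha_a$. The positive roots are
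$\alpha_1,\alpha_2,\alpha_3$, the eight roots $\gamma_S$, and
$\theta=2\alpha_0+\alpha_1+\alpha_2+\alpha_3$.

\begin{theorem}\label{thm:D4}
Let $\bl$ be given by \eqref{eq:D4} and $z=(z_0,z_1,z_2,z_3)$. The element
\begin{equation}\label{eq:D4element}
\sum_{a=1}^3c_a\,(g_{\{a\}}\otimes t^2)(g_{\{a\}^c}\otimes t^3),\qquad c_a\in\K,
\end{equation}
annihilates the generator of $\F(\bl;z)$ if and only if $(c_1,c_2,c_3)$ is a
multiple of $(z_0-z_1,\,z_0-z_2,\,z_0-z_3)$. Consequently,
$\F(\bl;z)\cong\F(\bl;z')$ if and only if $z$ and $z'$ are affinely equivalent.
\end{theorem}
\begin{proof}
Let $\n_i\subset\n$ be the annihilator of $v_{\lambda_i}$, and let
$N_i=U(\n)/U(\n)\n_i$, with generator $v_i$. The preimage of $\bigoplus_i\n_i$ under
the evaluation map $\n[t]\to\n^{\oplus4}$ is the subalgebra
$$
\fa=\bigoplus_\gamma f_\gamma\otimes P_\gamma\K[t],\qquad
P_\gamma=\prod_{i:\ \langle\lambda_i,\gamma^\vee\rangle\ne0}(t-z_i).
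$$
Hence, $N:=U\otimes_{U(\fa)}\K$ is equal to $N_0\otimes N_1\otimes N_2\otimes N_3$.
Denote its generator by $v$ and put $F_dN=U_{\Le d}v$. For $\{a,b,c\}=\{1,2,3\}$, we
have
$$
P_{\alpha_0}=t-z_0,\qquad P_{\alpha_a}=(t-z_b)(t-z_c),\qquad
P_{\alpha_0+\alpha_a}=(t-z_0)(t-z_b)(t-z_c).
$$
For all other positive roots, $P_\gamma=\prod_{i=0}^3(t-z_i)$.

In Lemma~\ref{lem:PBW}, put the elements $f_a\otimes t^k$, $a\Ge1$, first, and order
the elements $g_S\otimes t^k$ by increasing $|S|$. The vectors $xv$, $x\in\X$, form
a basis of $N$, and those with $\deg x\Le d$ form a basis of $F_dN$. Among them are
the three vectors of degree $5$
$$
w_a=(g_{\{a\}}\otimes t^2)(g_{\{a\}^c}\otimes t^3)\,v.
$$
Let $\pi$ be the coordinate projection of $N$ onto the span of the basis vectors
that contain no $f_a\otimes t^k$ with $a\Ge1$. It preserves each $F_dN$ and fixes
each $w_a$. Since $f_1,f_2,f_3$ commute, we also have
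\begin{equation}\label{eq:pi}
\pi\big((f_a\otimes t^k)N\big)=0,\qquad a\Ge1,\quad k=0,1.
\end{equation}

Let $L$ be the kernel of $N\to T$ in depth $\theta$. Apart from those already
imposed in $N_i$, the only relation in \eqref{eq:presentation} of depth at most
$\theta$ is $f_0^2v_{\lambda_0}=0$. Therefore, $L$ is spanned by the vectors
$$
(f_1\otimes p_1)(f_2\otimes p_2)(f_3\otimes p_3)\,
\big(f_0^2v_0\otimes v_1\otimes v_2\otimes v_3\big),\qquad p_a\in\K[t].
$$
Divide each $p_a$ by $P_{\alpha_a}$. By \eqref{eq:pi}, the terms containing a
remainder are annihilated by $\pi$. An element $f_a\otimes qP_{\alpha_a}$ acts on
$N_0\otimes v_1\otimes v_2\otimes v_3$ through the factor $N_0$ only. Hence,
$\pi(L)=\K\,\pi(u)$, where
$$
u:=\big(f_1f_2f_3f_0^2v_0\big)\otimes v_1\otimes v_2\otimes v_3
=\sum_S\big(g_Sg_{S^c}v_0\big)\otimes v_1\otimes v_2\otimes v_3\ \in L.
$$
The second equality is the Leibniz rule together with $f_av_0=0$ for $a\Ge1$.

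Let $q_S$ be the scalar multiple of $P_{\gamma_S}/(t-z_0)$ with $q_S(z_0)=1$. Then
$g_S\otimes q_S$ acts on $N_0\otimes v_1\otimes v_2\otimes v_3$ as $g_S$ on the
factor $N_0$. So,
$$
u=\sum_S(g_S\otimes q_S)(g_{S^c}\otimes q_{S^c})\,v.
$$
The degree of $q_S$ is $0,2,3,3$ for $|S|=0,1,2,3$, respectively. Put
$\Pi=\prod_{a=1}^3(z_0-z_a)$. The leading coefficient of $q_S$ is $(z_0-z_a)/\Pi$
for $S=\{a\}$ and $1/\Pi$ for $|S|=2$. Interchanging the two factors in a summand of
$u$ changes it by an element of $(f_\theta\otimes\K[t])v$, which lies in $F_3N$
because $\deg P_\theta=4$. We obtain
\begin{equation}\label{eq:leading}
u\equiv\pi(u)\equiv\frac{2}{\Pi^2}\sum_{a=1}^3(z_0-z_a)\,w_a\pmod{F_4N}.
\end{equation}

The element \eqref{eq:D4element} annihilates the generator of $\F(\bl;z)$ if and
only if $\sum_ac_aw_a\in F_4N+L$. By \eqref{eq:leading}, this holds for
$c_a=z_0-z_a$. Conversely, if it holds, then applying $\pi$ gives
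$\sum_ac_aw_a\in F_4N+\K\,\pi(u)$. The vectors $w_a$ are linearly independent modulo
$F_4N$, so \eqref{eq:leading} proves the first statement. The second one follows
from the first and Lemma~\ref{lem:basic}.
\end{proof}

The \emph{truncated Weyl module} $W_N(\lambda)$ is the largest finite-dimensional
module over $\g\otimes\K[t]/t^N$ generated by a vector of weight $\lambda$ that is
annihilated by $x\otimes t^k$ for all positive root vectors $x$ and $k\Ge0$, and by
$h\otimes t^k$ for all $h$ in the Cartan subalgebra and $k\Ge1$. By
Lemma~\ref{lem:basic}(1), it maps onto every fusion product of $N$ irreducible
modules whose highest weights add up to $\lambda$.

The lists $(\lambda_1,\dots,\lambda_N)$ with sum $\lambda$ are ordered in
\cite{CFS}. One list dominates another if, for every positive root $\gamma$ and
every $k$, the sum of the $k$ smallest numbers
$\langle\lambda_i,\gamma^\vee\rangle$ is at least as large for the first list as for
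the second. The conjecture of Chari, Fourier, and Sagaki, as stated in
\cite{KL,FMM}, says that $W_N(\lambda)$ is the fusion product of a maximal list
whenever $N\Le\sum_i\langle\lambda,\alpha_i^\vee\rangle$.

\begin{corollary}\label{cor:Weyl}
In type $D_4$, let $\lambda=\omega_0+2\omega_1+2\omega_2+2\omega_3$. The list
\eqref{eq:D4} dominates all lists of four dominant weights with sum $\lambda$, but
$$
\dim W_4(\lambda)>28\cdot56^3.
$$
Thus, $W_4(\lambda)$ is not isomorphic to the fusion product of this list for any
choice of parameters.
\end{corollary}
\begin{proof}
Up to order, the numbers $\langle\lambda_i,\gamma^\vee\rangle$ are $(0,0,1,1)$ for
$\gamma=\alpha_a$, $a\Ge1$, and $(2,2,2,2)$ for $\gamma=\theta$. For
$\gamma=\gamma_S$ with $|S|=0,1,2,3$, they are
$$
(0,0,0,1),\qquad(0,1,1,1),\qquad(1,1,1,2),\qquad(1,2,2,2),
$$
respectively. In each case, they differ by at most one, which proves the first
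claim. The module $W_4(\lambda)$ maps onto $\F(\bl;z)$ for every $z$. If its
dimension were $28\cdot56^3$, all of these maps would be isomorphisms, contradicting
Theorem~\ref{thm:D4}.
\end{proof}

\end{document}
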